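# No EPTAS for Correlated Equilibria in Polyhedral Games: PPAD-Hardness at Constant Accuracy

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the cost of computing and learning approximate correlated equilibria (CE) in *polyhedral games*, where each player chooses among exponentially many binary vectors of dimension $d$. Swap-regret dynamics find an $\varepsilon$-CE in $(d/\varepsilon)^{O(1/\varepsilon)}$ rounds. Recent hardness results exclude polynomial time only when $\varepsilon$ is inverse polynomial in $d$.

We prove that the exponent of $d$ must grow as $\varepsilon$ decreases. It is PPAD-hard to find an $\varepsilon$-CE that is a mixture of $d^{\,c\log(1/\varepsilon)/\log\log(1/\varepsilon)}$ product distributions, where $c>0$ is an absolute constant. This holds for constant $\varepsilon$, in symmetric games with $O(\log d)$ players, polynomial-time computable losses and trivially computable kernels. Unless PPAD is easy, there is therefore no efficient polynomial-time approximation scheme (EPTAS), and no polynomial-time algorithm attains an error that tends to zero, however slowly. The same construction gives an unconditional lower bound on the number of rounds of payoff-based learning in self-play.

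## 1 Introduction

Correlated equilibrium [Aum74] is the standard example of a solution concept that players can learn. If every player has small swap regret, the time-average of play is an approximate CE [BM07]. When each player has polynomially many actions, this takes polynomial time, however many players there are. In many such games even an exact CE can be computed, in the form of a polynomial-size mixture of product distributions [PR08].

**Correlated equilibria in polyhedral games.** In a polyhedral game [FLLK22], an action is a vector in $\{0,1\}^d$, such as an allocation of soldiers, a spanning tree or a path. Each player's cost is linear in her own action. Kontogiannis et al. [KPF+25] showed that kernelization yields efficient payoff-based dynamics for *coarse* correlated equilibria of these games. As their main open problem, they asked for a fully polynomial approximation scheme for CE.

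Two regimes are understood. For each fixed $\varepsilon$, the algorithms of [DDFG24, PR24a] run in polynomial time, with an exponent proportional to $1/\varepsilon$. At the other end, Anagnostides et al. [ADF+26b] proved that for every $C$ there is a $c$ such that finding a $d^{-c}$-CE supported on $d^C$ profiles is PPAD-hard. Their theorem covers concave games and, assuming PCP for PPAD, multilinear polytope games.

These results leave room for a runtime such as $2^{1/\varepsilon}\,\mathrm{poly}(d)$. Two-player games give some reason for hope: Chen et al. [CDF+26] compute an $\varepsilon$-CE of a bilinear game whose number of components does not depend on $d$ at all. This leads to the following question:

> *Can approximate CE of multi-player polyhedral games be learned, or even computed centrally, with a fixed polynomial dependence on the dimension, if the dependence on the accuracy may be arbitrary?*

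**Main Contributions and Techniques.** The answer is no, unless PPAD is easy. Say that a distribution has *rank* at most $T$ if it is a mixture of $T$ product distributions. We prove that finding an $\varepsilon$-CE of rank $d^{\,c\log(1/\varepsilon)/\log\log(1/\varepsilon)}$ is PPAD-hard (Theorem 3.1). This rules out an EPTAS. Together with [DDFG24, PR24a], it also locates the boundary of tractability: every constant error is attainable in polynomial time, and no vanishing error is (Corollary 3.2). For payoff-based dynamics, the bound holds without any complexity assumption (Corollary 3.3).

| Work | Games | Accuracy | Result |
|---|---|---|---|
| [DDFG24, PR24a] | polyhedral, efficient kernel | any $\varepsilon$ | rank $(d/\varepsilon)^{O(1/\varepsilon)}$ is attainable |
| [CDF+26] | two players, bilinear | constant | rank $O_\varepsilon(1)$ is attainable |
| [PR24b] | three players, extensive-form | constant | rank $2^{(\log d)^{1-o(1)}}$ is hard† |
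| [ADF+26b] | $O(1)$ players, multilinear | $d^{-c(C)}$ | support $d^C$ is hard‡ |
| **This work** | $O(\log d)$ players, circuit losses | constant $\varepsilon(C)$ | rank $d^C$ is PPAD-hard |

*Table 1: Computing $\varepsilon$-CE with exponentially many actions, where $d$ stands for the size of the game. †: Unless PPAD has quasi-polynomial algorithms. ‡: PPAD-hard, assuming PCP for PPAD.*

In our game, the players' actions generate a random *transcript* in $H$ stages. Let $q=\Theta(\log(1/\varepsilon))$. The proof has three parts.

1. *Each stage produces entropy $\Omega(q)$.* The players forecast $q$ copies of a fixed-point iteration, run at geometrically separated step sizes. Unless they find a fixed point, each copy must fluctuate even given the slower ones. The use of several step sizes to force entropy is due to [ADF+26b]. Each new step size costs accuracy, so we reuse the *same* $q$ step sizes at every stage, conditioned on the transcript so far. This forces rank $e^{\Omega(qH)}$.
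2. *The dimension pays only for what a player does not know.* There are far too many transcripts to give each its own coordinates. However, a player's recommendation typically predicts all but $O(\log q)$ nats of each stage. A hash table of size $e^{O(H\log q)}$ therefore serves her almost as well as a full table. The ratio $q/\log q$ is the exponent in our theorem.
3. *States can be rounded cheaply.* We use a PPAD-hard map whose states have only $O(1)$ large coordinates. Then $O(q)$ randomly shifted grids suffice for nearly all players to round the state in the same way.

**Remark 1.1.** *As in the general model of [KPF+25], a loss vector may be any function of the opponents' actions. Ours are computed by polynomial-size circuits. The games of [ADF+26b] have fewer players and more explicit payoffs, so neither theorem contains the other. Our bound concerns mixtures of product distributions, which include explicitly listed distributions and time-averages of independent play. It does not cover samplers of unrestricted rank.*

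Further related work, and the sources of the other ideas we use, are in Appendix A.

## 2 Preliminaries

**Polyhedral Games.** There are $M$ players with a common action set $\mathcal V\subseteq\{0,1\}^d$. At a profile $x$, player $i$ pays $L_i(x)=\ell_i(x_{-i})\cdot x_i$. The loss vector $\ell_i(x_{-i})\in\mathbb R^d_+$ is computed by a given circuit. We require $L_i(x)\in[0,1]$ and write $|\mathcal G|$ for the description size of the game.

A *product action set* splits the coordinates into $m$ groups, and an action selects one coordinate from each group. Its kernel, in the sense of [FLLK22], is a product of $m$ sums.

**Correlated Equilibria and Rank.** A distribution $\mu$ on $\mathcal V^M$ is an $\varepsilon$-CE if, for every player $i$ and every $\phi:\mathcal V\to\mathcal V$,
$$\mathbb E_{x\sim\mu}\big[L_i(x)-L_i(\phi(x_i),x_{-i})\big]\le\varepsilon .$$
It has rank at most $T$ if $x_1,\dots,x_M$ are independent given some random index $t\in[T]$. An algorithm *computes* a CE if it writes down such a mixture, with each factor given as an explicit list or as a sampling circuit. Its runtime is then at least the rank.

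**Theorem 2.1** ([DDFG24]; see also [PR24a]). *For $N$ actions and costs in $[0,1]$, there is an online algorithm with average swap regret at most $\varepsilon$ after $(\log N/\varepsilon)^{O(1/\varepsilon)}$ rounds. Its iterates are mixtures of multiplicative-weights distributions.*

With an efficient kernel these iterates can be sampled [KPF+25], and expected loss vectors can be estimated from samples. This gives a randomized algorithm for $\varepsilon$-CE with runtime $(d/\varepsilon)^{O(1/\varepsilon)}\mathrm{poly}(|\mathcal G|)$. We use this fact only for comparison.

**End-of-Line.** Successor and predecessor circuits describe a loopless directed graph on $U=\{0,1\}^n$, with all in-degrees and out-degrees at most one. The vertex $0$ has an outgoing arc and no incoming arc. A *solution* is any other vertex of total degree one. Finding one is PPAD-complete [Pap94]. By padding, we assume that the circuits have size $O(n)$. We also delete all cycles of length two, which does not change the solutions.

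**Tools.** We use the following list-decoding theorem.

**Theorem 2.2** ([GS99]). *Given $N$ distinct points of $\mathbb F\times\mathbb F$, one can list in time $\mathrm{poly}(N,|\mathbb F|)$ all polynomials of degree at most $k$ that pass through more than $\sqrt{kN}$ of them.*

Entropy $\mathrm{Ent}$ and mutual information $I$ are measured in nats, and $\|\cdot\|$ is the Euclidean norm. Let $\mathcal N(u)$ be the Gaussian law with mean $u$ and identity covariance. If $\|u-u'\|=r$, the total variation distance between $\mathcal N(u)$ and $\mathcal N(u')$ is $\Pr[|Z|\le r/2]$ for a standard normal $Z$. These two laws satisfy
$$\mathrm{KL}=r^2/2,\qquad \mathrm{TV}\le r/2,\qquad \mathrm{TV}\ge r/4\ \text{ if } r\le\sqrt2. \tag{1}$$

## 3 Hardness of Correlated Equilibria at Constant Accuracy

In the games below, each action *names* a list of vertices. The list can be computed from the action in polynomial time.

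**Theorem 3.1** (Low-Rank CE Solve End-of-Line). *There are absolute constants $c_0,\varepsilon_0>0$ with the following property. Given an End-of-Line instance and $\varepsilon\le\varepsilon_0$, one can construct in time $\mathrm{poly}(n/\varepsilon)$ a symmetric polyhedral game with a product action set, dimension $d\ge n/\varepsilon$, and at most $\varepsilon^{-1/2}\ln d$ players. Put*
$$R(\varepsilon)=c_0\,\frac{\ln(1/\varepsilon)}{\ln\ln(1/\varepsilon)} .$$
*In every $\varepsilon$-CE of rank at most $d^{R(\varepsilon)}$, with probability more than $1/4$ some player's action names a solution.*

**Corollary 3.2** (No EPTAS).

- *(a) For every $C$ there is a constant $\varepsilon>0$ such that computing an $\varepsilon$-CE of rank at most $d^C$ is PPAD-hard, even with $O(\log d)$ players.*
- *(b) Unless $\mathrm{PPAD}\subseteq\mathrm{FP}$, no algorithm computes an $\varepsilon$-CE in time $f(\varepsilon)\,|\mathcal G|^{O(1)}$, for any function $f$.*
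- *(c) Unless $\mathrm{PPAD}\subseteq\mathrm{FP}$, no polynomial-time algorithm computes an $\varepsilon(d)$-CE, for any function $\varepsilon(d)\to0$.*

*For randomized algorithms, or outputs that use sampling circuits, the same holds with randomized reductions and randomized polynomial time.*

**Corollary 3.3** (Rounds to Learn $\varepsilon$-CE). *Fix $\varepsilon\le\varepsilon_0$. Consider learning dynamics that access the losses only through the vectors $\ell_i(x_{-i})$ at the profiles played. There are games of arbitrarily large dimension $d$ in which, with probability $1-o(1)$, the empirical distribution of play is not an $\varepsilon$-CE at any round $T\le d^{R(\varepsilon)}$.*

Corollary 3.3 covers bandit, semi-bandit and full-information feedback. It allows unlimited computation and communication among the players. Both corollaries are proved in Appendix G.

**Remark 3.4.** *Theorem 3.1 applies to all three kinds of action sets in [KPF+25], although our losses do not separate across edges or battlefields. A product action set is both the set of spanning trees and the set of end-to-end paths of a chain of parallel edges.*

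*For Colonel Blotto, suppose there are $m$ groups of size $K+1$. Take $m+1$ battlefields and $mK$ soldiers. The count on each of the first $m$ battlefields, capped at $K$, selects a coordinate of the corresponding group, and the last battlefield has no loss. This map is onto, and it sends an $\varepsilon$-CE to an $\varepsilon$-CE of no larger rank. The dimension grows only polynomially.*

## 4 The Forecasting Game

### 4.1 A Sparse Brouwer Map

Let $\mathcal S=\{z\in\mathbb R^U_+:\|z\|_1\le1\}$, and let $e_v$ be the unit vector of vertex $v$. Vectors in $\mathcal S$ are stored by listing their nonzero entries. The Euclidean diameter of $\mathcal S$ is at most $\sqrt2$.

**Lemma 4.1.** *There is a polynomial-time computable map $G:\mathcal S\to\mathcal S$ such that:*

1. *$G(z)$ has at most three nonzero entries;*
2. *$\|G(z)-G(z')\|_\infty\le125\,\|z-z'\|_\infty$;*
3. *if $\|G(z)-z\|_\infty\le1/100$, then the support of $z$ contains a solution.*

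### 4.2 Tables, Forecasts and Transcripts

**Parameters.** We do not optimize constants. Let $\xi=10^{-13}$, and let $q$ be the largest integer with $\xi^{20q}\ge\varepsilon$. By choosing $\varepsilon_0$ small, we may assume that $q$ exceeds any absolute constant. Set
$$\delta=\xi^{5q},\qquad Q=q/\xi^2,\qquad D=\lceil n/\varepsilon\rceil,\qquad H=\Big\lfloor\frac{\ln D}{\ln 3Q}\Big\rfloor,\qquad M=H/\delta^2 .$$
Then $\varepsilon\le\delta^4$, $D\ge\delta^{-4}$ and $H\ge1$. The *step sizes* and *dissent thresholds* are
$$\gamma_j=\xi^{2q-j}\quad(j\in[q]),\qquad \eta_h=\tfrac18(1+q/H)^{h-H}\quad(h\in[H]).$$
They satisfy $6\sqrt\delta\le\xi\gamma_1$ and $\delta\le e^{-q}/8\le\eta_h\le1/8$.

**Transcripts.** For a *shift* $\sigma\in\{0,\dots,Q-1\}$, let $\lfloor\cdot\rfloor_\sigma$ round each coordinate down to the grid
$$\{0\}\cup\{\xi(k+\sigma/Q):k=1,2,\dots\}.$$
A rounded vector of $\mathcal S$ has at most $1/\xi$ nonzero entries. A *transcript* is a sequence of at most $H$ pairs $(\sigma,b)$. In each pair, the *symbol* $b$ is either $\bot$ or a $q$-tuple of vectors of $\mathcal S$ rounded with shift $\sigma$.

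**Hashing.** Let $\mathbb F$ be a field of characteristic two with $D^6\le|\mathbb F|<2D^6$. A *key* is a pair $\kappa=(\tau,v)$ of a transcript and a vertex. Transcripts and keys have $O(Hqn)\le D^2$ bits. We encode each injectively as a polynomial over $\mathbb F$ of degree less than $D^2$. Two distinct such polynomials agree at a random point with probability at most $D^{-4}$.

A seed $\alpha\in\mathbb F$ sends a transcript $\tau$ to the *cell* $\tau(\alpha)$. A seed $\beta=(\beta_1,\beta_2)\in\mathbb F^2$ sends a key to the sign $\chi_\beta(\kappa)=(-1)^{\langle\beta_2,\kappa(\beta_1)\rangle}$, where field elements are read as bit vectors. Thus
$$0\le\mathbb E_\beta[\chi_\beta(\kappa)\chi_\beta(\kappa')]\le D^{-4}\qquad\text{for }\kappa\ne\kappa'. \tag{2}$$

**Actions.** An action of player $i$ is a table with entries
$$x_i[h,j,\alpha,\beta,c]\in\delta^2\mathbb Z\cap[-1,1],\qquad h\in[H],\ \ 0\le j\le q,\ \ \alpha,c\in\mathbb F,\ \ \beta\in\mathbb F^2 .$$
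In one-hot representation, these tables form a product action set with $D\le d\le D^{26}$.

**Forecasts.** To read $x_i$ at a transcript $\tau$ of length $h-1$, put
$$y_{i,j}(v)=\mathbb E_{\alpha,\beta}\big[x_i[h,j,\alpha,\beta,\tau(\alpha)]\,\chi_\beta(\tau,v)\big],\qquad p_{i,j}(v)=\max\{y_{i,j}(v)-\delta,\,0\}.$$
The vectors $p_{i,1},\dots,p_{i,q}$ are the *forecasts* of player $i$. She is *present* at $\tau$ if they all lie in $\mathcal S$ and $y_{i,0}(0)\ge1-\delta$. The second condition tests whether her table has singled out $\tau$ from the other transcripts that share its cells.

The action $x_i$ *names* $v$ if $\mathbb E_\beta\big[x_i[h,j,\alpha,\beta,c]\,\chi_\beta(\tau,v)\big]>\delta$ for some $h,j,\alpha,c,\tau$. In particular, it names every vertex in the support of one of its forecasts.

> **Algorithm 1: Transcript of a profile $x$**
>
> Let $\tau_0$ be empty. For $h=1,\dots,H$:
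>
> 1. Read every action at $\tau_{h-1}$. Let $W$ be the set of present players.
> 2. For $j\in[q]$, let $z_j$ be the average of $p_{i,j}$ over $i\in W$, or $0$ if $W=\emptyset$.
> 3. Set the *targets* $s_0=e_0$ and $s_j=(1-\gamma_j)z_j+\gamma_jG(z_j)$ for $j\in[q]$.
> 4. Draw a uniform shift $\sigma_h$. The *guess* of player $i$ is $g_{i,h}=\lfloor(p_{i,1},\dots,p_{i,q})\rfloor_{\sigma_h}$ if $i\in W$, and $\bot$ otherwise.
> 5. If some $g\ne\bot$ is guessed by a fraction $\rho>1-2\eta_h$ of all $M$ players, set $b_h=g$ with probability $\min\{1,(\rho-1+2\eta_h)/\eta_h\}$. In all other cases set $b_h=\bot$.
> 6. Append $(\sigma_h,b_h)$ to $\tau_{h-1}$ to obtain $\tau_h$.

**Costs.** The *run without $i$* is Algorithm 1 with player $i$ treated as absent at every stage. It does not depend on $x_i$. Player $i$ pays
$$L_i(x)=\frac14\,\mathbb E\Big[\Big(x_i[h,j,\alpha,\beta,\tau_{h-1}(\alpha)]-\sum_{v}s_j(v)\,\chi_\beta(\tau_{h-1},v)\Big)^2\Big]. \tag{3}$$
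The expectation is over the run without $i$ and over uniform $h,j,\alpha,\beta$, and $s_j$ is the target at stage $h$. This cost lies in $[0,1]$. It is a sum of nonnegative terms, each depending on one entry of $x_i$. It is therefore linear in the one-hot representation of $x_i$, and the game is symmetric and polyhedral.

**Lemma 4.2.** *The vertices named by an action, and the loss vectors $\ell_i(x_{-i})$, can be computed in time $\mathrm{poly}(D)$. The End-of-Line instance is used only as an oracle.*

## 5 The Entropy of the Transcript

Fix an $\varepsilon$-CE $\mu$ of rank at most $T$. Draw $x\sim\mu$ and run Algorithm 1 with all players. Independently, draw a uniform stage $h$ and a uniform player $i$.

Write $\tau=\tau_{h-1}$, $\sigma=\sigma_h$ and $b=b_h$, and note that $\tau$ determines $h$. Let $z_j$, $s_j$ and $p_j=p_{i,j}$ be the values at stage $h$. Let $w\in\{0,1\}$ indicate that $i$ is present at $\tau$.

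The first lemma is the only place where we use the equilibrium condition. It says that present players are calibrated, and that a player is present if she could have put the transcript on a short list.

**Lemma 5.1** (Calibration).

1. *For every $j\in[q]$ and every function $\varphi(i,x_i,\tau)\in\mathbb R^U$ with $\|\varphi\|\le1$, we have $|\mathbb E[w\langle\varphi,p_j-s_j\rangle]|\le3\sqrt\delta$.*
2. *If each $\mathcal L(i,x_i,h)$ is a set of at most $D^2$ transcripts, then $\Pr[w=0,\ \tau\in\mathcal L(i,x_i,h)]\le18\delta$.*

We track the total entropy of the symbols, and the rate of absence relative to the dissent threshold:
$$\mathcal E=\sum_{k=1}^H\mathrm{Ent}(b_k\mid\tau_{k-1},\sigma_k),\qquad A=\mathbb E\Big[\frac{1-w}{\eta_h}\Big].$$
A symbol other than $\bot$ appears only when almost everyone has guessed it, so a typical player can compress the transcript. A few players may still be surprised so badly that they stay absent from then on. The thresholds $\eta_h$ increase so that these players do not block later stages.

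**Lemma 5.2** (Compression). *We have $\mathcal E\le2\ln(TD)$ and $A\le144e^q\delta+\dfrac{2\mathcal E}{q\ln D}$.*

In the other direction, a typical stage has entropy $\Omega(q)$ unless the players have found a solution.

**Lemma 5.3** (Entropy Production). *Suppose that $A\le\xi$, and that with probability at least $3/4$ no action names a solution. Then $\mathcal E\ge10\,\xi qH$.*

The lemmas are proved in Appendices B–F. Together they give the main result.

**Proof of Theorem 3.1.** The game is constructible by Lemma 4.2, and $M\le\varepsilon^{-1/2}\ln d$. Let $\Lambda=\xi q/\ln 3Q$, which is at least $1$ for large $q$. Suppose that $T\le D^{\Lambda}$ and that a solution is named with probability at most $1/4$. Lemma 5.2 gives
$$\mathcal E\le4\Lambda\ln D,\qquad A\le144e^q\delta+\frac{8\xi}{\ln3Q}\le\xi .$$
Since $H\ge\ln D/(2\ln 3Q)$, Lemma 5.3 gives $\mathcal E\ge5\Lambda\ln D$, a contradiction. Finally, $D^\Lambda\ge d^{\Lambda/26}$ and $\Lambda=\Theta(\ln(1/\varepsilon)/\ln\ln(1/\varepsilon))$. ∎

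## 6 Conclusion

We showed that, unless PPAD is easy, the approximation scheme for CE in multi-player polyhedral games cannot be improved to one with a fixed polynomial dependence on the dimension. Efficient kernels do not remove this obstacle. Several questions remain open:

- The optimal exponent of $d$ lies between $\Omega(\log(1/\varepsilon)/\log\log(1/\varepsilon))$ and $O(1/\varepsilon)$. What is its true order?
- We use $\Theta(\log d)$ players so that no single player influences the transcript. Does the theorem hold with three players?
- Does it hold for the separable losses of network congestion games, with PPAD replaced by a suitable subclass?

## A Extended Related Work

**Swap regret.** The multi-scale algorithms of [DDFG24, PR24a] were extended to combinatorial bandits in [KPMP26]. Against an adversary, swap regret in extensive-form games has no polynomial rate [DFG+24], and high-dimensional calibration needs $d^{\tilde\Omega(\log(1/\varepsilon))}$ rounds [Pen25]. Adversarial bounds do not by themselves constrain self-play in a fixed game, or centralized computation.

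**Hardness of CE.** Before [ADF+26b], CE in concave games was known to be as hard as finding the fixed point of a contraction [ADF+26a]. In two-player extensive-form games, finding a CE of quadratic support is PPAD-hard [CHPS26]. Hardness of low-rank equilibria in normal-form games, at vanishing accuracy, is proved in [CDF+26].

**Techniques.** Repeating a hard game so that the history reveals the hidden component of a mixture goes back to [FGK23] and was developed in [PR24b]. In the extensive-form version, each history has its own coordinates, so the rank bound stays below the size of the game. We pass that point by hashing histories, with the recommendation acting as side information in the sense of [SW73].

The forward, inward and backward layers of the map $G$ follow the pattern of [HPV89]. Randomly shifted rounding is a standard device, used for example in [SZ99]. The signs $\chi_\beta$ are a small-bias construction of [AGHP92].

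## B The Sparse Brouwer Map: Proof of Lemma 4.1

**Definition.** Let $r=r(z)$ be the maximum of $z(u)+z(v)$ over all arcs $(u,v)$. If $r\le0.8$, put $G(z)=e_0$.

Otherwise take a maximizing arc $(u,v)$. Let $u^-$ be the predecessor of $u$, or $u$ itself if there is none. Let $v^+$ be the successor of $v$, or $v$ itself if there is none. Let $\lambda:[-1,2]\to\mathcal S$ interpolate linearly through $e_{u^-},e_u,e_v,e_{v^+}$ at $-1,0,1,2$. Define the position
$$a=\frac{(z(v)-\frac14)_+}{(z(u)-\frac14)_++(z(v)-\frac14)_+}\in[0,1].$$
The denominator is at least $0.3$. Let $\theta$ rise linearly from $0$ to $1$ on $[0.8,0.85]$, and let $\zeta$ rise linearly from $-1$ to $1$ on $[0.85,0.9]$. Both are constant outside these intervals. Set
$$G(z)=\theta(r)\,\lambda\big(a+\zeta(r)\big)+(1-\theta(r))\,e_0 .$$

This does not depend on the choice of arc. Two distinct maximizing arcs must be consecutive, say $(u^-,u)$ and $(u,v)$. Then $z(u^-)$ and $z(v)$ are at most $0.2$, so the two positions are $1$ and $0$. Both describe the point $e_u$, and moving by $\zeta(r)\in[-1,1]$ from it gives the same result.

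Property 1 is immediate. Evaluating $G$ requires only the arcs near the support of $z$.

**Lipschitz constant.** The set $\mathcal S$ is covered by finitely many closed convex pieces: the set $\{r\le0.8\}$ and, for each arc, the set where that arc is maximizing and $r\ge0.8$. The formulas agree on overlaps.

On a piece of the second kind, the $\ell_\infty$ Lipschitz constants of $\theta(r)$, $\zeta(r)$, $a$ and $\lambda$ are at most $40$, $80$, $4$ and $1$. So $G$ is $125$-Lipschitz on each piece, and hence along every segment of $\mathcal S$.

**Approximate fixed points.** Suppose that $\|G(z)-z\|_\infty\le0.01$. Then $r(G(z))\le r+0.02$. Note that $r(e_0)=1$.

- *Case $r\le0.8$.* Here $r(G(z))=1$, which is impossible.
- *Case $r\ge0.85$.* The point $G(z)$ lies on an arc, so $r(G(z))=1$ and $r\ge0.98$. Hence $G(z)=(1-a)e_v+ae_{v^+}$. There are no 2-cycles, so this vector vanishes at $u$. Thus $z(u)\le0.01$, $a=1$ and $G(z)=e_{v^+}$. Since $z(v)\ge0.97$, we must have $v^+=v$, and $v$ is a solution.
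- *Case $0.8<r<0.85$.* Now $G(z)=\theta\big((1-a)e_{u^-}+ae_u\big)+(1-\theta)e_0$, which vanishes at $v$. Thus $z(v)\le0.01$, $a=0$ and $z(u)\ge0.79$. If $u=0$, then $G(z)=e_0$, which is impossible as in the first case. So $u\ne0$, and $G(z)(u)>0$ forces $u^-=u$. Hence $u$ is a solution. ∎

## C Computing the Losses: Proof of Lemma 4.2

Fix $h,j,\alpha,c$. For $\beta_1,u\in\mathbb F$, let
$$\hat x(\beta_1,u)=\mathbb E_{\beta_2}\big[x_i[h,j,\alpha,(\beta_1,\beta_2),c]\,(-1)^{\langle\beta_2,u\rangle}\big].$$
By Parseval's identity, $\sum_u\hat x(\beta_1,u)^2\le1$. So at most $4|\mathbb F|/\delta^2$ points $(\beta_1,u)$ have $\hat x>\delta/2$.

The correlation of these table entries with a key $\kappa$ equals $\mathbb E_{\beta_1}\hat x(\beta_1,\kappa(\beta_1))$. If it exceeds $\delta$, then $\kappa$ passes through more than $\delta|\mathbb F|/2$ of those points. Since $|\mathbb F|\ge16D^2/\delta^4$,
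$$\delta|\mathbb F|/2\ge\sqrt{D^2\cdot4|\mathbb F|/\delta^2}.$$
Theorem 2.2 therefore lists all such keys. Ranging over $h,j,\alpha,c$ gives all named vertices. The forecasts at any transcript are supported on these vertices, so they can be computed too.

For a fixed profile, each stage of Algorithm 1 has at most $2Q$ outcomes. There are thus at most $(2Q)^H\le D$ possible runs. We enumerate them with their probabilities and targets, which are rationals of polynomial length, and read off the loss vector from (3). ∎

## D Calibration: Proof of Lemma 5.1

We first analyze the run without $i$, and then compare it with the full run.

**Step 1: Table entries are close to conditional means.** Fix $i$. In Steps 1–3, all variables refer to the run without $i$.

Let $x_i^*[h,j,\alpha,\beta,c]$ be the conditional expectation of $\sum_vs_j(v)\chi_\beta(\tau,v)$ given $x_i,h,j,\alpha,\beta$ and $\tau(\alpha)=c$. Set it to $0$ if this event is null. It is a function of the recommendation $x_i$, so player $i$ may deviate to this table, rounded to the grid.

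The bias–variance identity and the CE condition show that the entry read in (3) satisfies
$$\mathbb E\big[(x_i[\cdot]-x_i^*[\cdot])^2\big]\le4\varepsilon+\delta^4\le5\delta^4 .$$
Define a function of $(x_i,\tau)$ by
$$\mathrm{err}^2=\sum_{j=0}^q\mathbb E_{\alpha,\beta}\Big[\big((x_i-x_i^*)[h,j,\alpha,\beta,\tau(\alpha)]\big)^2\Big].$$
Then $\mathbb E[\mathrm{err}^2]\le5(q+1)\delta^4\le\delta^3$. Call $(x_i,\tau)$ *good* if $\mathrm{err}\le\delta/4$. By Markov's inequality, it is good with probability at least $1-16\delta$.

**Step 2: Reading a good table.** Let $\bar s_j=\mathbb E[s_j\mid x_i,\tau]\in\mathcal S$. Let $P$ be the law of $\tau$ given $(x_i,h)$, and put
$$\omega_\alpha=\frac{P(\tau)}{\sum_{\tau':\,\tau'(\alpha)=\tau(\alpha)}P(\tau')},\qquad\omega=\mathbb E_\alpha[\omega_\alpha].$$
For fixed $\alpha$, the entry $x_i^*[h,j,\alpha,\beta,\tau(\alpha)]$ is a combination of the signs $\chi_\beta(\kappa)$. Its coefficients are nonnegative, sum to at most one, and do not depend on $\beta$. The coefficient of the key $(\tau,v)$ is $\omega_\alpha\bar s_j(v)$.

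By (2) and Cauchy–Schwarz, a good pair therefore satisfies
$$|y_{i,j}(v)-\omega\bar s_j(v)|\le\mathrm{err}+D^{-4}\le\delta/2\qquad\text{for all }j,v. \tag{4}$$
In particular, $0\le p_j\le\bar s_j$ coordinatewise, so $p_j\in\mathcal S$. Also $|y_{i,0}(0)-\omega|\le\delta/2$, because $s_0=e_0$.

**Step 3: The two claims for the run without $i$.** Suppose that the pair is good and $w=1$. Then $\omega\ge1-3\delta/2$, and (4) gives $0\le\bar s_j-p_j\le3\delta$ coordinatewise. This vector has $\ell_1$-norm at most one, so $\|\bar s_j-p_j\|\le\sqrt{3\delta}$. Since $w$, $p_j$ and $\varphi$ are functions of $(x_i,\tau)$,
$$\big|\mathbb E[w\langle\varphi,p_j-s_j\rangle]\big|=\big|\mathbb E[w\langle\varphi,p_j-\bar s_j\rangle]\big|\le\sqrt{3\delta}+16\sqrt2\,\delta\le2\sqrt\delta. \tag{5}$$

Next suppose that the pair is good and $P(\tau)\ge D^{-3}$. The other transcripts in the cell of $\tau$ have expected mass at most $D^{-4}$. So $1-\omega\le1/D\le\delta/2$, and $w=1$. The members of $\mathcal L$ with $P(\tau)<D^{-3}$ have total probability at most $1/D$. Hence
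$$\Pr[w=0,\ \tau\in\mathcal L]\le16\delta+1/D\le17\delta. \tag{6}$$

**Step 4: Restoring player $i$.** Couple the two runs with the same shifts and the same uniform random numbers in line 5. While the transcripts agree, removing $i$ lowers the share of at most one guess, by $1/M$. At most one guess has a share above $3/4$. So the runs separate at stage $h$ with probability at most $1/(M\eta_h)$, and overall with probability at most $H/(M\eta_1)\le\delta$. Together with (6), this proves the second claim.

Suppose that the transcripts agree and $i\in W$. Removing $i$ moves $z_j$ by at most $\sqrt2/|W|$. By Lemma 4.1, it moves $s_j$ by at most $(1+125\sqrt6)\sqrt2/|W|\le500/|W|$.

For uniform $i$, the expectation of $1/|W|$ on the event $i\in W$ is at most $1/M$. Passing to the full run therefore changes the expectation in (5), averaged over $i$, by at most $2\sqrt2\,\delta+500/M\le\sqrt\delta$. This proves the first claim. ∎

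## E Compression: Proof of Lemma 5.2

**A code for each player.** Let $P_k(\cdot\mid\tau_{k-1},\sigma_k)$ be the conditional law of $b_k$, defined arbitrarily on null events. Put $\iota_k=-\ln P_k(b_k\mid\tau_{k-1},\sigma_k)\ge0$, so that $\mathcal E=\sum_k\mathbb E[\iota_k]$.

Given $x_i$, define a distribution $\pi_i$ on transcripts stage by stage. Choose the shift uniformly. Then, with probability $1/3$ each, output $\bot$, output the guess of player $i$, or sample from $P_k$. Since $H\ln3Q\le\ln D$, for every $h$ we have
$$-\ln\pi_i(\tau_h)\le\ln D+B_{i,h},\qquad B_{i,h}=\sum_{k\le h}\mathbf 1\{b_k\notin\{\bot,g_{i,k}\}\}\,\iota_k .$$
Whenever $b_k\ne\bot$, at most a $2\eta_k$ fraction of the players failed to guess it. Therefore
$$\frac1M\sum_i\mathbb E[B_{i,h}]\le\sum_{k\le h}2\eta_k\,\mathbb E[\iota_k]. \tag{7}$$

**The entropy bound.** By Gibbs' inequality and (7), the average of $\mathrm{Ent}(\tau_H\mid x_i)$ over the players is at most $\ln D+\mathcal E/4$.

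Let $t\in[T]$ be the index of the mixture component. Then $I(x_i;\tau_H)\le\ln T+I(x_i;\tau_H\mid t)$. The actions are independent given $t$, so
$$\sum_iI(x_i;\tau_H\mid t)\le I(x;\tau_H\mid t)\le\mathrm{Ent}(\tau_H).$$
Averaging the identity $\mathrm{Ent}(\tau_H)=I(x_i;\tau_H)+\mathrm{Ent}(\tau_H\mid x_i)$ over the players gives
$$\mathrm{Ent}(\tau_H)\le\ln(TD)+\mathrm{Ent}(\tau_H)/M+\mathcal E/4 .$$
Since $\mathcal E\le\mathrm{Ent}(\tau_H)$ and $M\ge4$, we obtain $\mathcal E\le2\ln(TD)$.

**The absence bound.** Let $\mathcal L(i,x_i,h)$ consist of the transcripts of length $h-1$ with $\pi_i$-probability at least $D^{-2}$. There are at most $D^2$ of them.

If $\tau_{h-1}\notin\mathcal L$, then $B_{i,h-1}>\ln D$. By Lemma 5.1, Markov's inequality and (7),
$$A\le\frac{18\delta}{\eta_1}+\frac{2}{H\ln D}\sum_{k}\mathbb E[\iota_k]\sum_{h>k}\frac{\eta_k}{\eta_h}.$$
The inner sum is at most $\sum_{l\ge1}(1+q/H)^{-l}=H/q$, and $\eta_1\ge e^{-q}/8$. The claim follows. ∎

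## F Entropy Production: Proof of Lemma 5.3

Since $A\le\xi$, we have $\Pr[w=1]\ge1/2$. A star denotes conditioning on $w=1$. Under this conditioning, $i$ is uniform on $W$ given $(x,\tau)$. Together with Lemma 5.1, this gives
$$\mathbb E^*[p_j\mid x,\tau]=z_j,\qquad\big|\mathbb E^*\langle\varphi,p_j-s_j\rangle\big|\le6\sqrt\delta\le\xi\gamma_j \tag{8}$$
for every $j\in[q]$ and every $\varphi(i,x_i,\tau)$ of norm at most one.

Write $f_j=G(z_j)-z_j$ for the *drift*, so that $s_j=z_j+\gamma_jf_j$. Write $z=(z_1,\dots,z_q)$, and define $p$ likewise.

**Step 1: Present players nearly agree.** Apply (8) with $\varphi=p_j$. Since $s_j$ is a function of $(x,\tau)$,
$$\mathbb E^*\|p_j\|^2\le\mathbb E^*\langle z_j,s_j\rangle+\xi\gamma_j\le\mathbb E^*\|z_j\|^2+2\gamma_j .$$
Because $z_j$ is a conditional mean of $p_j$, it follows that
$$\mathbb E^*\|p_j-z_j\|^2\le2\gamma_j. \tag{9}$$

**Step 2: The drift averages out, even given the slower copies.** For the analysis only, let $Y_j$ be $z_j$ plus an independent standard Gaussian vector in $\mathbb R^U$. Put $\bar f_j=\mathbb E^*[f_j\mid\tau,Y_{<j}]$. We claim that
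$$\mathbb E^*\|\bar f_j\|\le7\sqrt\xi. \tag{10}$$

Let $\psi(\tau,Y_{<j})$ be the unit vector in the direction of $\bar f_j$, or $0$ where that direction is undefined. Define its smoothing $\Psi(\tau,u)=\mathbb E_{y\sim\mathcal N(u)}\psi(\tau,y)$. Then $\|\Psi\|\le1$, and by (1) the map $\Psi(\tau,\cdot)$ is $1$-Lipschitz.

Let $\Psi_z=\Psi(\tau,z_{<j})$ and $\Psi_p=\Psi(\tau,p_{<j})$. By construction and by (9),
$$\mathbb E^*\|\bar f_j\|=\mathbb E^*\langle\Psi_z,f_j\rangle,\qquad\mathbb E^*\|\Psi_p-\Psi_z\|^2\le\sum_{k<j}2\gamma_k\le4\xi\gamma_j .$$
The vector $\Psi_p$ is a function of $(x_i,\tau)$, so it is a valid test function in (8). The vector $\Psi_z$ is a function of $(x,\tau)$, so $\mathbb E^*\langle\Psi_z,p_j-z_j\rangle=0$. Hence
$$
\begin{aligned}
\gamma_j\,\mathbb E^*\langle\Psi_p,f_j\rangle&\le\mathbb E^*\langle\Psi_p,p_j-z_j\rangle+\xi\gamma_j\\
&=\mathbb E^*\langle\Psi_p-\Psi_z,p_j-z_j\rangle+\xi\gamma_j\\
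&\le\sqrt{4\xi\gamma_j\cdot2\gamma_j}+\xi\gamma_j\le4\sqrt\xi\,\gamma_j .
\end{aligned}
$$
Since $\|f_j\|\le\sqrt2$, we also have $\mathbb E^*\langle\Psi_z-\Psi_p,f_j\rangle\le\sqrt{8\xi\gamma_j}\le3\sqrt\xi$. Together these prove (10).

**Step 3: Each copy carries new information.** With conditional probability at least $1/2$, no action names a solution. On that event the support of $z_j$ contains no solution. Lemma 4.1 then gives $\mathbb E^*\|f_j\|_\infty\ge1/200$.

Let $z_j'$ be a conditionally independent copy of $z_j$ given $(\tau,Y_{<j})$, and let $f_j'$ be its drift. By (10), Jensen's inequality and Lemma 4.1,
$$\frac1{200}-7\sqrt\xi\le\mathbb E^*\|f_j-\bar f_j\|_\infty\le\mathbb E^*\|f_j-f_j'\|_\infty\le126\,\mathbb E^*\|z_j-z_j'\| .$$
So $\mathbb E^*\|z_j-z_j'\|\ge10^{-5}$.

Let $\nu$ be the conditional law of $Y_j$ given $(\tau,Y_{<j})$. The triangle inequality and (1) give
$$\mathbb E^*\,\mathrm{TV}(\mathcal N(z_j),\nu)\ge\tfrac12\,\mathbb E^*\,\mathrm{TV}(\mathcal N(z_j),\mathcal N(z_j'))\ge10^{-5}/8 .$$
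By Pinsker's and Jensen's inequalities,
$$I^*(z_j;Y_j\mid\tau,Y_{<j})=\mathbb E^*\,\mathrm{KL}(\mathcal N(z_j)\,\|\,\nu)\ge2\,(10^{-5}/8)^2\ge30\xi .$$
The chain rule now yields
$$I^*(z;Y\mid\tau)\ge30\xi q. \tag{11}$$

**Step 4: The symbol is usually the rounded state.** Call $\sigma$ *unsafe* if some coordinate of $z$ is at distance less than $\xi/(2Q)$ from a nonzero point of its grid. Each coordinate makes at most one shift unsafe, and only if the coordinate exceeds $\xi/2$. There are at most $2q/\xi$ such coordinates. The shift is independent of $z$, so it is unsafe with probability at most $2q/(\xi Q)=2\xi$.

Call a player *bad* if she is absent or $\|p-z\|_\infty\ge\xi/(2Q)$. If the shift is safe, every player who is not bad guesses $\lfloor z\rfloor_\sigma$. If in addition at most an $\eta_h$ fraction of the players are bad, then $b=\lfloor z\rfloor_\sigma$.

By Markov's inequality and (9), the bad fraction exceeds $\eta_h$ with probability at most
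$$\mathbb E\Big[\frac{\mathbf 1\{i\text{ is bad}\}}{\eta_h}\Big]\le A+\frac{(2Q/\xi)^2\cdot4\gamma_q}{\eta_1}\le\xi+128\,q^2e^q\xi^{q-6}\le2\xi .$$
So $\Pr[b\ne\lfloor z\rfloor_\sigma]\le4\xi$, and $\Pr^*[b\ne\lfloor z\rfloor_\sigma]\le8\xi$.

**Step 5: The symbol retains the information.** Let $\hat z=b$ if $b\ne\bot$, and $\hat z=0$ otherwise. Rounding lowers each coordinate by less than $2\xi$, so $\|z_j-\hat z_j\|^2\le2\xi$ when $b=\lfloor z\rfloor_\sigma$. In every case, $\|z_j-\hat z_j\|^2\le2$.

Mutual information is at most the expected divergence from any fixed reference law. Taking $\mathcal N(\hat z)$ as the reference given $(\tau,\sigma,b)$ and using (1),
$$I^*(z;Y\mid\tau,\sigma,b)\le\tfrac12\,\mathbb E^*\|z-\hat z\|^2\le\tfrac q2\,(2\xi+16\xi)=9\xi q .$$
The shift remains independent of $(\tau,z,Y)$ after conditioning on $w=1$. So (11) gives
$$30\xi q\le I^*(z;Y\mid\tau,\sigma)\le\mathrm{Ent}^*(b\mid\tau,\sigma)+9\xi q .$$
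Finally, conditioning on $w$ cannot increase entropy. Therefore
$$\mathcal E/H=\mathrm{Ent}(b\mid\tau,\sigma)\ge\Pr[w=1]\cdot\mathrm{Ent}^*(b\mid\tau,\sigma)\ge10\xi q .$$
This proves the lemma. ∎

## G Consequences of Theorem 3.1

### G.1 Proof of Corollary 3.2

Given $C$, choose a constant $\varepsilon\le\varepsilon_0$ with $R(\varepsilon)\ge C$. Consider an $\varepsilon$-CE of rank at most $d^C$ in the game of Theorem 3.1. If its factors are listed, some listed action names a solution, and Lemma 4.2 finds it. If they are sampling circuits, one sampled profile yields a solution with probability more than $1/4$. This proves (a).

Our games have size $d^{O(1)}$, with an exponent independent of $\varepsilon$. An algorithm as in (b) or (c) therefore has a constant $C$ such that, for each fixed $\varepsilon$ and all large $n$, its output has rank at most $d^C$. Choose $\varepsilon$ for this $C$ as in (a). In case (c), the output is an $\varepsilon$-CE as soon as $\varepsilon(d)\le\varepsilon$. In both cases the algorithm solves all sufficiently large End-of-Line instances in polynomial time. ∎

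### G.2 Proof of Corollary 3.3

Let the End-of-Line graph be a uniformly random Hamiltonian path starting at $0$. A query returns both neighbors of a vertex. The only solution is the last vertex of the path.

Simulate $\lfloor d^{R(\varepsilon)}\rfloor$ rounds of the dynamics, and then query every vertex named by a played action. By Lemma 4.2, this takes $K=\mathrm{poly}(n)$ queries for fixed $\varepsilon$. The empirical distribution of $T$ rounds has rank at most $T$. If it is an $\varepsilon$-CE at any of these rounds, Theorem 3.1 shows that one of the queries is the last vertex.

Until that vertex is queried, the revealed arcs split $U$ into at least $2^n-2K$ paths. Given the answers, the paths that do not contain $0$ occur in uniformly random order. Each query therefore hits the last vertex with probability at most $1/(2^n-2K-1)$.

The total success probability is $o(1)$ on average over the graph. It is therefore $o(1)$ for some graph of each size. ∎
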